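\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\omega}

\begin{document}

\title[Quenched Invariance Principle via excursions]
{A short proof of the Quenched Invariance Principle for random conductance
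models with long-range jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider random walks on $\Z^d$ driven by stationary ergodic conductances
$\{C_{x,y}\}$, with no restriction on the length of the jumps. Biskup, Chen,
Kumagai and Wang proved a Quenched Invariance Principle (QIP) when
$\sum_xC_{0,x}|x|^2\in L^p$ and the nearest-neighbor resistances are in $L^q$,
with $1/p+1/q<2/d$. We give a short proof that needs only $p=q=1$, in every
dimension. The maximal ergodic inequality controls the corrector on a
stationary set of good sites, and time reversal controls it during the
excursions of the walk from that set. No Sobolev inequalities, heat-kernel
bounds or elliptic regularity are used. As a consequence, a QIP holds for
long-range percolation with all nearest-neighbor edges present and any exponent
larger than $d+2$.
\end{abstract}

\maketitle

\section{Introduction}

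A conductance configuration on $\Z^d$ is an array
$\w=\{C_{x,y}\colon x,y\in\Z^d\}$ of non-negative numbers with
$C_{x,y}=C_{y,x}$. It defines a Markov chain $Z=\{Z_n\colon n\ge0\}$ that steps
from $x$ to $y$ with probability
\begin{equation}
\mathsf P(x,y):=\frac{C_{x,y}}{\pi(x)},\qquad \pi(x):=\sum_{y\in\Z^d}C_{x,y}.
\end{equation}
We write $P^0_\w$ for the law of this chain started at the origin and $E^0_\w$
for the corresponding expectation. The configuration is drawn from a law $\BP$,
with expectation $\E$, on the space $\Omega$ of all such arrays. The shifts act
on $\Omega$ by $C_{x,y}(\tau_z\w):=C_{x+z,y+z}(\w)$, and $|x|$ is the Euclidean
norm.

\begin{assumption}\label{ass1}
The law $\BP$ is invariant and ergodic under the group
$\{\tau_z\colon z\in\Z^d\}$, and $\E\,C_{0,0}<\infty$.
\end{assumption}

The question is whether $Z$ converges to Brownian motion under diffusive
scaling. After averaging over $\w$, the answer is positive by the work of Kipnis
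and Varadhan~\cite{KV} and De Masi, Ferrari, Goldstein and Wick~\cite{DFGW},
under the following first-moment conditions:

\begin{assumption}\label{ass2}
We have
\begin{equation}\label{E:mom}
\E\sum_{x\in\Z^d}C_{0,x}|x|^2<\infty\qquad\text{and}\qquad
\E\,\frac1{C_{0,x}}<\infty\quad\text{for }|x|=1.
\end{equation}
\end{assumption}

\noindent
The two assumptions imply that $\E\pi(0)<\infty$ and that all nearest-neighbor
conductances are positive a.s. In particular, the chain is well defined.

Convergence for almost every individual $\w$, known as the \emph{Quenched
Invariance Principle} (QIP), has required more. For nearest-neighbor walks it
was obtained by Sidoravicius and Sznitman~\cite{SS} in the uniformly elliptic
case, and for percolation clusters and i.i.d.\ conductances
in~\cite{SS,BB,MP,Mathieu,BP,BD,ABDH}. For general ergodic nearest-neighbor
conductances, \eqref{E:mom} is known to suffice in $d=1,2$
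(Biskup~\cite{Biskup}), while a QIP may fail without first moments (Barlow,
Burdzy and Tim\'ar~\cite{BBT}). In higher dimensions, Andres, Deuschel and
Slowik~\cite{ADS} used Moser iteration to treat conductances in $L^p$ with
inverses in $L^q$ when $1/p+1/q<2/d$. Bella and Sch\"affner~\cite{BS} relaxed
this to $1/p+1/q<2/(d-1)$.

Long jumps were included by Biskup, Chen, Kumagai and Wang. Their main
result~\cite[Theorem~2.2]{BCKW} is a QIP in $d\ge2$ under Assumption~\ref{ass1}
and the condition that, for some $p,q\in(1,\infty)$,
\begin{equation}\label{E:pq}
\sum_{x\in\Z^d}C_{0,x}|x|^2\in L^p(\BP),\qquad
\frac1{C_{0,x}}\in L^q(\BP)\ \text{ for }|x|=1,\qquad
\frac1p+\frac1q<\frac2d.
\end{equation}
Their proof time-changes, localizes and truncates the walk. It then derives
weighted Sobolev and Nash inequalities, off-diagonal heat-kernel bounds and
exit-time estimates. The same relation between $p$ and $q$ appears in the recent
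heat-kernel bounds of Andres, Chen, Slowik and Yin~\cite{ACSY}.

The purpose of this note is to replace all of that analysis by two elementary
estimates. As these involve only first moments, the resulting theorem is also
stronger.

\section{Main results}

\subsection{QIP under first moments}
For $n\ge1$, let $B^{(n)}$ be the continuous path that equals $Z_k/\sqrt n$ at
time $k/n$, for all $k\ge0$, and is linear in between.

\begin{definition}
A QIP \emph{holds} if there is a non-random, positive definite matrix $\Sigma$
with the following property. For $\BP$-a.e.\ $\w$ and every $T>0$, the process
$B^{(n)}$ converges in law under $P^0_\w$, in the space $\CC([0,T])$ with the
uniform norm, to a centered Brownian motion with covariance $\Sigma$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $d\ge1$, Assumptions~$\ref{ass1}$ and~$\ref{ass2}$ imply a QIP.
\end{theorem}

Since \eqref{E:pq} implies \eqref{E:mom}, this contains the theorem
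of~\cite{BCKW}. We know of no earlier proof under \eqref{E:mom} alone in
$d\ge3$, even for nearest-neighbor walks. For long-range percolation we get:

\begin{corollary}\label{cor:LRP}
Let $\mathfrak p\colon\Z^d\to[0,1]$ be an even function with $\mathfrak p(0)=0$,
$\mathfrak p(x)=1$ for $|x|=1$ and $\sum_x\mathfrak p(x)|x|^2<\infty$. Join each
unordered pair $\{x,y\}$ by an edge with probability $\mathfrak p(x-y)$,
independently of the other pairs. The simple random walk on the resulting graph
satisfies a QIP.
\end{corollary}

For $\mathfrak p(x)=|x|^{-s+o(1)}$ this covers all $s>d+2$. The range $s>2d$ was
treated in~\cite{BCKW}, where the range $d+2<s\le2d$ is posed as a problem.

\subsection{Sublinearity along the path}
As usual, we write
\begin{equation}
Z_k=\Psi(Z_k)-\chi(Z_k),
\end{equation}
where $\Psi(Z_k)$ is a martingale and $\chi$ is the \emph{corrector}, whose
construction is recalled in Section~\ref{S:corr}. The martingale satisfies an
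invariance principle by classical arguments, so the issue is the size of $\chi$.
The bound $\max_{|x|\le n}|\chi(x)|=o(n)$ would suffice, but the examples
in~\cite[Section~2.2]{BCKW} show that it can fail under \eqref{E:mom}. We prove
instead the property suggested in~\cite[Section~2.4]{BCKW}:

\begin{theorem}\label{thm:path}
Under Assumptions~$\ref{ass1}$ and~$\ref{ass2}$, for $\BP$-a.e.\ $\w$,
\begin{equation}
\frac1{\sqrt n}\max_{0\le k\le n}\bigl|\chi(Z_k)\bigr|
\,\underset{n\to\infty}\longrightarrow\,0\qquad\text{in $P^0_\w$-probability.}
\end{equation}
\end{theorem}

\subsection{Main ideas}
The proof rests on two observations.
\begin{enumerate}
\item There is a set $G\subseteq\Omega$ of probability close to one such that,
for $\w\in G$, the bound $|\chi(x)|\le K+\epsilon|x|$ holds at every
\emph{good site}, meaning every $x$ with $\tau_x\w\in G$
(Proposition~\ref{P:good}).
\item For \emph{any} set $G$, the largest change of $\chi$ during an excursion
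of the stationary walk from the good sites has a finite second moment
(Proposition~\ref{P:exc}). The reason is that an excursion read backwards is
again an excursion.
\end{enumerate}
By (2) and the Borel--Cantelli lemma, all excursions begun by time $n$ change
$\chi$ by $o(\sqrt n)$. This is an almost-sure statement, so it passes from the
stationary walk to almost every fixed environment. The rest is covered by (1).
We never need to know the shape of the bad set or how the walk is distributed in
space.

The ingredients have a history. Observation (1) is an ergodic version of
Lipschitz truncation (Acerbi and Fusco~\cite{AF}; see Haj\l asz~\cite{Hajlasz}
for the pointwise inequality). It is closely related to the maximal inequalities
for cocycles of Boivin and Derriennic~\cite{BoD} and to the sublinearity on
average of Berger and Biskup~\cite{BB}. Observation (2) combines Kac's
formula~\cite{Kac} with the forward-backward martingale decomposition of Lyons
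and Zheng~\cite{LZ}; see~\cite{NPSS} for a discrete-time form and~\cite{BBOS}
for a recent use in the annealed theory. Watching the walk only on a good set
goes back to Mathieu~\cite{Mathieu} and Biskup and Prescott~\cite{BP}. There the
good set is a cluster of well-behaved edges, and percolation estimates bound its
holes. Ba and Mathieu~\cite{BaM} reached first-moment conditions for diffusions
in a periodic potential, using a time change and a weighted Sobolev inequality.
What appears to be new here is to define the good set through the corrector
itself and to apply the Lyons--Zheng decomposition to a single excursion.

Sections~\ref{S:env}, \ref{S:corr} and~\ref{S:mart} are classical
(see~\cite{Kozlov,DFGW,MP,Biskup}) and are included to make the proof complete.
Apart from textbook facts, we quote only Wiener's maximal inequality and the
martingale functional central limit theorem. Both are stated where they are
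used.

\subsection{Open problems}
The method gives no pointwise information on transition probabilities, so it
does not recover the heat-kernel estimates of~\cite{BCKW} or address the local
limit theorem asked for there. It also leaves open Corollary~\ref{cor:LRP} with
some nearest-neighbor edges missing, because the proof of
Proposition~\ref{P:good} follows lattice paths.

\section{The corrector, good sites and excursions}

Assumptions~\ref{ass1} and~\ref{ass2} are in force from now on. We write
$e_1,\dots,e_d$ for the coordinate vectors.

\subsection{The stationary walk}\label{S:env}
Let $\w_k:=\tau_{Z_k}\w$ be the environment seen from the walk. Define
\begin{equation}
\Q(\dd\w):=\frac{\pi(0)}{\E\pi(0)}\,\BP(\dd\w),\qquad
\bP(\dd\w\,\dd Z):=\Q(\dd\w)\,P^0_\w(\dd Z),
\end{equation}
with expectations $\E_\Q$ and $\bE$. The measures $\Q$ and $\BP$ are equivalent,
so a $\bP$-a.s.\ statement holds $P^0_\w$-a.s.\ for $\BP$-a.e.\ $\w$. The time
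shift is $\theta(\w,Z):=(\w_1,\{Z_{k+1}-Z_1\colon k\ge0\})$.

\begin{lemma}\label{L:rev}
For each $m\ge1$, the reversal
\begin{equation}\label{E:rev}
\bigl(\w,\{Z_k\colon0\le k\le m\}\bigr)\longmapsto
\bigl(\w_m,\{Z_{m-k}-Z_m\colon0\le k\le m\}\bigr),
\end{equation}
which turns $\w_k$ into $\w_{m-k}$, preserves the law under $\bP$. Moreover,
$\theta$ preserves $\bP$ and the Markov chain $\{\w_k\}$ is stationary and
ergodic.
\end{lemma}

\begin{proof}
With respect to the product of $\BP$ and the counting measure on paths
$(z_0=0,z_1,\dots,z_m)$, the law in question has density
\[
\frac1{\E\pi(0)}\,
\frac{C_{z_0,z_1}\cdots C_{z_{m-1},z_m}}{\pi(z_1)\cdots\pi(z_{m-1})}.
\]
The reversal preserves the product measure because $\BP$ is shift invariant, and
it preserves the density because the conductances are symmetric. The case $m=1$
shows that $\w_1$ has law $\Q$. By the Markov property, $\theta$ then preserves
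$\bP$.

A stationary Markov chain is ergodic if every measurable set $A$ with
$\one_A(\w_1)=\one_A(\w_0)$ a.s.\ is trivial. Since $C_{0,e_i}>0$, such a set
obeys $\one_A\circ\tau_{e_i}=\one_A$ a.s.\ for all $i$. It is thus trivial by
the ergodicity of $\BP$.
\end{proof}

\subsection{The corrector}\label{S:corr}
A \emph{cocycle} is a measurable map $u\colon\Omega\times\Z^d\to\R^d$ such that,
for $\BP$-a.e.\ $\w$,
\begin{equation}\label{E:coc}
u(\w,y)-u(\w,x)=u(\tau_x\w,y-x),\qquad x,y\in\Z^d.
\end{equation}
We abbreviate $u(\w,x)$ to $u(x)$ and note that $u(0)=0$. Since $\Z^d$ is
countable, exceptional null sets can be taken shift invariant, and we discard
them without comment. Let $\HH$ be the space of cocycles, up to a.s.\ equality,
with
\begin{equation}
\|u\|^2:=\E\sum_{x\in\Z^d}C_{0,x}|u(x)|^2<\infty.
\end{equation}
Put $c_0:=\max_i(\E\,C_{0,e_i}^{-1})^{1/2}$. The Cauchy--Schwarz inequality
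gives
\begin{equation}\label{E:L1}
\E|u(e_i)|\le c_0\|u\|,\qquad i=1,\dots,d,
\end{equation}
and so $\E|u(x)|\le c_0|x|_1\|u\|$ by \eqref{E:coc}. A Cauchy sequence in $\HH$
therefore converges in $L^1(\BP)$ at each $x$. The limit is a cocycle, and
Fatou's lemma gives convergence in norm. Hence $\HH$ is a Hilbert space.

By \eqref{E:mom}, $\HH$ contains the cocycle $x\mapsto x$. As $\E\pi(0)<\infty$,
it also contains the gradient $\nabla\phi(\w,x):=\phi(\tau_x\w)-\phi(\w)$ of
every bounded measurable $\phi\colon\Omega\to\R^d$. Let $\HH_\nabla$ be the
closure of the space of these gradients. Define $-\chi$ to be the orthogonal
projection of $x\mapsto x$ onto $\HH_\nabla$, and set
\begin{equation}
\Psi(x):=x+\chi(x),\qquad
\Sigma:=\frac1{\E\pi(0)}\,\E\sum_{x\in\Z^d}C_{0,x}\Psi(x)\Psi(x)^{\mathsf T}.
\end{equation}

\begin{lemma}\label{L:harm}
We have $\sum_xC_{0,x}\Psi(x)=0$ a.s., and $\Sigma$ is positive definite.
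\end{lemma}

\begin{proof}
The sum converges absolutely in $L^1(\BP)$ by Cauchy--Schwarz. Let $\phi$ be
bounded. Shifting $\w$ by $-x$ and using $\Psi(\tau_{-x}\w,x)=-\Psi(\w,-x)$, we
get
\[
\E\bigl[C_{0,x}\Psi(x)\cdot(\phi\circ\tau_x)\bigr]
=-\E\bigl[C_{0,-x}\Psi(-x)\cdot\phi\bigr].
\]
Orthogonality of $\Psi$ and $\nabla\phi$ thus reads
$-2\,\E[\phi\cdot\sum_xC_{0,x}\Psi(x)]=0$. As $\phi$ is arbitrary, the first
claim follows.

Gradients have mean zero, so $\E\chi(e_i)=0$ by \eqref{E:L1}. For $a\in\R^d$
this gives
\[
a_i^2=\bigl(\E[a\cdot\Psi(e_i)]\bigr)^2
\le c_0^2\,\E\bigl[C_{0,e_i}(a\cdot\Psi(e_i))^2\bigr].
\]
Summing over $i$ yields $|a|^2\le c_0^2\,\E\pi(0)\;a\cdot\Sigma a$.
\end{proof}

\subsection{Good sites}
Let $\Lambda_r:=[-r,r]^d\cap\Z^d$, and regard $\Z^i$ as the subgroup generated
by $e_1,\dots,e_i$. For $g\ge0$ in $L^1(\BP)$, set
\begin{equation}
g^*(\w):=\max_{1\le i\le d}\ \sup_{r\in\{0,1,\dots\}}\
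\frac1{(2r+1)^i}\sum_{y\in\Lambda_r\cap\Z^i}g(\tau_y\w).
\end{equation}
Wiener's maximal inequality (\cite{Wiener}; see also
\cite[Chapter~6]{Krengel}) holds for every measure-preserving action of $\Z^i$,
ergodic or not. Applied with $i=1,\dots,d$, it gives a constant $c_1=c_1(d)$
such that
\begin{equation}\label{E:Wiener}
\BP(g^*>\lambda)\le c_1\lambda^{-1}\,\E g,\qquad\lambda>0.
\end{equation}

\begin{proposition}\label{P:good}
For each $\epsilon>0$ there are a measurable set $G\subseteq\Omega$ with
$\BP(G)\ge1-\epsilon$ and a constant $K<\infty$ such that
\begin{equation}\label{E:good}
\w\in G\ \text{ and }\ \tau_x\w\in G\quad\Longrightarrow\quad
|\chi(\w,x)|\le K+\epsilon|x|.
\end{equation}
\end{proposition}

\begin{proof}
Write $\chi=\nabla\phi+\eta$ with $\phi$ bounded. Since $\chi\in\HH_\nabla$, we
can make $\|\eta\|$ as small as we like. Let $g:=\sum_{i=1}^d|\eta(e_i)|$, so
that $\E g\le dc_0\|\eta\|$ by \eqref{E:L1}.

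Join $0$ to $z\in\Lambda_r$ by changing one coordinate at a time, in increasing
order of the index. Along this path, \eqref{E:coc} gives
\[
|\eta(\w,z)|\le\sum_{i=1}^d\ \sum_{t=-r}^r
g\bigl(\tau_{(z_1,\dots,z_{i-1},t,0,\dots,0)}\w\bigr).
\]
When we sum over $z\in\Lambda_r$, each point of $\Lambda_r\cap\Z^i$ occurs
$(2r+1)^{d-i+1}$ times in the $i$-th term. Hence
\begin{equation}\label{E:avg}
\sum_{z\in\Lambda_r}|\eta(\w,z)|\le d\,(2r+1)^{d+1}g^*(\w).
\end{equation}
Now let $x\ne0$ and $r:=|x|_\infty$. For each $z\in\Lambda_r$ we have
$z-x\in\Lambda_{2r}$ and $\eta(\w,x)=\eta(\w,z)-\eta(\tau_x\w,z-x)$. Average
over $z\in\Lambda_r$ and apply \eqref{E:avg} to $(\w,r)$ and to
$(\tau_x\w,2r)$. With $c_2:=5d\,2^d$, the result is
\begin{equation}
|\eta(\w,x)|\le c_2|x|\bigl(g^*(\w)+g^*(\tau_x\w)\bigr).
\end{equation}
So \eqref{E:good} holds with $G:=\{g^*\le\epsilon/(2c_2)\}$ and
$K:=2\sup|\phi|$. By \eqref{E:Wiener}, the complement of $G$ has probability at
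most $2dc_0c_1c_2\|\eta\|/\epsilon$. This is at most $\epsilon$ once $\|\eta\|$
is small enough.
\end{proof}

\subsection{Excursions}
Given a measurable set $G\subseteq\Omega$, define
\begin{equation}\label{E:W}
R:=\inf\{k\ge1\colon\w_k\in G\},\qquad
W:=\one_G(\w)\sup_{0\le k<R}\bigl|\chi(Z_k)\bigr|.
\end{equation}

\begin{proposition}\label{P:exc}
For every such $G$ we have $\bE W^2\le16\,\sigma^2$, where
$\sigma^2:=\|\chi\|^2/\E\pi(0)$.
\end{proposition}

\begin{proof}
Let $\mu$ be the restriction of $\bP$ to the event $\{\w\in G\}$. By Poincar\'e
recurrence, $R<\infty$ holds $\mu$-a.e. We first note Kac's bound: for
measurable $f\ge0$,
\begin{equation}\label{E:Kac}
\int\sum_{k=0}^{R-1}f(\w_k)\,\dd\mu\le\E_\Q f.
\end{equation}
Indeed, by \eqref{E:rev} the $k$-th term on the left equals
\[
\bE\bigl[f(\w_k);\ \w_0\in G,\ \w_1,\dots,\w_k\notin G\bigr]
=\bE\bigl[f(\w_0);\ \w_0,\dots,\w_{k-1}\notin G,\ \w_k\in G\bigr],
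\]
and the events on the right are disjoint for different $k$.

Set $v(\w):=E^0_\w\chi(Z_1)$ and $s(\w):=E^0_\w|\chi(Z_1)|^2$, so that
$|v|^2\le s$ and $\E_\Q s=\sigma^2$. By \eqref{E:coc} and the Markov property,
\begin{equation}
N_k:=\chi(Z_k)-\sum_{j=0}^{k-1}v(\w_j)
\end{equation}
is a square-integrable $\bP$-martingale with $N_0=0$ for the filtration $\FF_k$
generated by $\w,Z_0,\dots,Z_k$. It satisfies
$\bE(|N_{k+1}-N_k|^2\,|\,\FF_k)\le s(\w_k)$. Doob's $L^2$-inequality for
$\one_G(\w)N_{k\wedge R}$, followed by \eqref{E:Kac}, gives
\begin{equation}\label{E:Doob}
\int\max_{k\le R}|N_k|^2\,\dd\mu
\le4\int\sum_{k=0}^{R-1}s(\w_k)\,\dd\mu\le4\sigma^2.
\end{equation}
From $|v|^2\le s$ and \eqref{E:Kac} we also get
\begin{equation}\label{E:v}
\int\max_{k<R}|v(\w_k)|^2\,\dd\mu\le\sigma^2.
\end{equation}

Next consider the same process for the reversed excursion,
\begin{equation}
\widehat N_k:=\chi(Z_{R-k})-\chi(Z_R)-\sum_{j=0}^{k-1}v(\w_{R-j}),
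\qquad0\le k\le R.
\end{equation}
The event
\[
\{\w\in G,\,R=m\}=\{\w_0,\w_m\in G,\ \w_1,\dots,\w_{m-1}\notin G\}
\]
is invariant under the reversal \eqref{E:rev}. On this event the reversal turns
$N_k$ into $\widehat N_k$, by \eqref{E:coc}. Summing over $m$, we see that
\eqref{E:Doob} holds for $\widehat N$ as well.

Finally, $\widehat N_{R-k}-\widehat N_R=\chi(Z_k)+\sum_{j=1}^kv(\w_j)$. Adding
$N_k$ cancels all but two of the drift terms:
\begin{equation}
2\chi(Z_k)=N_k+\widehat N_{R-k}-\widehat N_R+v(\w_0)-v(\w_k),
\qquad0\le k\le R.
\end{equation}
Take the maximum over $k<R$ and then the norm in $L^2(\mu)$. By \eqref{E:Doob}
and \eqref{E:v}, the five terms on the right contribute at most
$2\sigma,2\sigma,2\sigma,\sigma$ and $\sigma$. Hence
$2(\bE W^2)^{1/2}\le8\sigma$.
\end{proof}

\section{Proof of the Quenched Invariance Principle}

\subsection{The martingale part}\label{S:mart}
We use the martingale functional central limit theorem in the following form
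(see \cite[Theorem~VIII.3.33]{JS}). Let $M$ be a square-integrable
$\R^d$-valued martingale for a filtration $\{\FF_k\}$, with $M_0=0$ and
increments $D_k:=M_k-M_{k-1}$. Suppose that, for a non-random matrix $\Sigma$
and each $\delta>0$, almost surely
\begin{equation}\label{E:LF}
\frac1n\sum_{k=1}^nE\bigl(D_kD_k^{\mathsf T}\,\big|\,\FF_{k-1}\bigr)\to\Sigma,
\qquad
\frac1n\sum_{k=1}^nE\bigl(|D_k|^2\one_{\{|D_k|>\delta\sqrt n\}}
\,\big|\,\FF_{k-1}\bigr)\to0.
\end{equation}
Then the linear interpolation of $k/n\mapsto M_k/\sqrt n$ converges in law, in
each $\CC([0,T])$, to a centered Brownian motion $B$ with covariance $\Sigma$.

\begin{lemma}\label{L:mart}
For $\BP$-a.e.\ $\w$, this conclusion holds for $M_k:=\Psi(Z_k)$ under $P^0_\w$.
\end{lemma}

\begin{proof}
The increments $D_k=\Psi(\w_{k-1},Z_k-Z_{k-1})$ obey
$\bE|D_k|^2=\|\Psi\|^2/\E\pi(0)<\infty$. Together with Lemma~\ref{L:harm}, this
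shows that $M$ is a square-integrable $P^0_\w$-martingale for a.e.\ $\w$. Define
\[
V(\w):=E^0_\w\bigl[\Psi(Z_1)\Psi(Z_1)^{\mathsf T}\bigr],\qquad
f_L(\w):=E^0_\w\bigl[|\Psi(Z_1)|^2\one_{\{|\Psi(Z_1)|>L\}}\bigr].
\]
The first average in \eqref{E:LF} equals $\frac1n\sum_{k<n}V(\w_k)$. By
Lemma~\ref{L:rev} and Birkhoff's theorem, it tends to $\E_\Q V=\Sigma$,
$\bP$-a.s. For each integer $L$, the second average is eventually at most
$\frac1n\sum_{k<n}f_L(\w_k)$, which tends to $\E_\Q f_L$, $\bP$-a.s. Since
$\E_\Q f_L\to0$ as $L\to\infty$, both conditions hold $P^0_\w$-a.s.\ for
a.e.\ $\w$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~$\ref{thm:path}$]
Fix $\epsilon\in(0,1/2]$. Take $G=G_\epsilon$ and $K$ from
Proposition~\ref{P:good}, define $W$ by \eqref{E:W}, and set
$W_j:=W\circ\theta^j$. Under $\bP$, the $W_j$ are identically distributed, and
they are square integrable by Proposition~\ref{P:exc}. Thus
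$\sum_j\bP(W_j>\delta\sqrt j\,)<\infty$ for all $\delta>0$. By the
Borel--Cantelli lemma $W_j/\sqrt j\to0$, and so
\begin{equation}\label{E:small}
\frac1{\sqrt n}\max_{j\le n}W_j\,\underset{n\to\infty}\longrightarrow\,0,
\qquad P^0_\w\text{-a.s., for $\BP$-a.e.\ }\w.
\end{equation}

Let $\w\in G$. Given $k\ge0$, let $j\le k$ be the last time with $\w_j\in G$; it
exists because $\w_0\in G$. Then $k-j<R\circ\theta^j$, and \eqref{E:coc} gives
\[
|\chi(Z_k)-\chi(Z_j)|=|\chi(\w_j,Z_k-Z_j)|\le W_j.
\]
At the good site $Z_j$, the bound \eqref{E:good} gives
\[
|\chi(Z_j)|\le K+\epsilon|Z_j|
\le K+\epsilon|\Psi(Z_j)|+\tfrac12|\chi(Z_j)|.
\]
Combining the two, we obtain
\begin{equation}
\max_{k\le n}|\chi(Z_k)|
\le2K+2\epsilon\max_{j\le n}|\Psi(Z_j)|+\max_{j\le n}W_j.
\end{equation}
By \eqref{E:small} and Lemma~\ref{L:mart}, for a.e.\ $\w\in G_\epsilon$ and all
$\delta>0$,
\begin{equation}\label{E:final}
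\limsup_{n\to\infty}P^0_\w\Bigl(\,\max_{k\le n}|\chi(Z_k)|>\delta\sqrt n\Bigr)
\le P\Bigl(\,\max_{t\le1}|B_t|\ge\frac\delta{4\epsilon}\Bigr).
\end{equation}
Now take $\epsilon:=2^{-m}$ with $m\ge1$. Since $\BP(G_{2^{-m}})\ge1-2^{-m}$,
almost every $\w$ lies in $G_{2^{-m}}$ for all large $m$. Letting $m\to\infty$
in \eqref{E:final} shows that its left-hand side vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
On $[0,T]$, the path $B^{(n)}$ differs from the linear interpolation of
$k/n\mapsto\Psi(Z_k)/\sqrt n$ by at most
$n^{-1/2}\max_{k\le\lceil Tn\rceil}|\chi(Z_k)|$. For a.e.\ $\w$ and all $T>0$,
this tends to zero in $P^0_\w$-probability by Theorem~\ref{thm:path}.
Lemma~\ref{L:mart} then gives convergence of $B^{(n)}$ to Brownian motion with
covariance $\Sigma$, which is positive definite by Lemma~\ref{L:harm}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:LRP}$]
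Let $C_{x,y}$ be the indicator that $\{x,y\}$ is an edge. The law of these
conductances is a shift-invariant product measure, and it is mixing, hence
ergodic. We have $C_{0,0}=0$, $C_{0,x}=1$ for $|x|=1$, and
$\E\sum_xC_{0,x}|x|^2=\sum_x\mathfrak p(x)|x|^2<\infty$. So
Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
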